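\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\re{\mathop{\rm Re}}
\def\scal{{\rm scal}}
\def\pf{\noindent{\it Proof:}~}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title{\bf Branch points of min-max spheres\\ of constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spheres of constant mean curvature in a Riemannian three-manifold arise as saddle points of area minus a multiple of volume, and min-max theory for mappings produces them as branched immersions. We show that the branch points can be eliminated, with no assumption on the metric. Every Riemannian three-sphere contains an immersed two-sphere of constant mean curvature $H$ and index at most one for almost every $H>0$, and for every $H>0$ if its scalar curvature is nonnegative. The proof extends the argument of Osserman and Gulliver from minima to mountain passes.
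\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian three-manifold, and let $h$ be a smooth positive function on $M$. In conformal coordinates $z=x+iy$, a mapping $f$ of a Riemann surface into $M$ has {\bf energy} and {\bf area}
$$E(f)=\frac12\int(|f_x|^2+|f_y|^2)\,dx\,dy\ \geq\ A(f)=\int|f_x\wedge f_y|\,dx\,dy .$$
If $f:S^2\to M$ is extended over the three-ball, the integral of the pull-back of $h\,{\rm vol}$ is a value of the {\bf enclosed volume} $V_h(f)$. Any two values differ by an integer multiple of $\int_Mh$. Critical points of $E-V_h$ satisfy
\begin{equation}\label{eq}
\frac{D}{\partial x}f_x+\frac{D}{\partial y}f_y=-h(f)\,f_x\times f_y .
\end{equation}
We call a nonconstant conformal solution an {\bf $h$-surface}, and an {\bf $h$-sphere} if its domain is $S^2$. Its mean curvature, the sum of the principal curvatures, is $h$. It is an immersion except at isolated {\bf branch points}, where $f_z=z^{m-1}(C+o(1))$ with $C\ne0$; the integer $m-1\ge1$ is the {\em order}. Its {\bf index} is that of the form
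\begin{equation}\label{Q}
\int(|\nabla\varphi|^2-\beta\varphi^2)\,dA,\qquad \beta=|B|^2+{\rm Ric}(\nu,\nu)+\partial_\nu h,
\end{equation}
where $\nu$ is the unit normal and $B$ is the second fundamental form. {\em Stable} means index zero. Points have zero capacity, so we may take $\varphi$ to vanish near any given finite set.

Let $H_0(M)$ be the infimum of $A(f)/V_1(f)$ over all null-homotopic $f:S^2\to M$ and all positive values of $V_1(f)$. If $M$ is diffeomorphic to $S^3$, a constant mapping can enclose all of $M$, so that $H_0(M)=0$. We shall prove

\begin{thm}\label{main}
{\rm(a)} For almost every $H>H_0(M)$, there is a smooth immersion $S^2\to M$ of constant mean curvature $H$ and index at most one.

{\rm(b)} Such an immersion exists for every $H>H_0(M)$ satisfying $\scal+\frac32H^2>0$ on $M$, with area at most $24\pi/\min(\scal+\frac32H^2)$.

In particular, an arbitrary Riemannian $S^3$ contains such a sphere for almost every $H>0$, and for every $H>0$ if $\scal\geq0$.
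\end{thm}

The closest earlier result is due to Cheng and Zhou \cite{CZ}. They found {\em branched} spheres of constant mean curvature $H$ in any Riemannian $S^3$ for almost every $H$, and for all $H$ with ${\rm Ric}>-\frac12H^2$. They observed (Remark 5.4 of \cite{CZ}) that scalar curvature would suffice for their area bound in the absence of branch points. The later theorems of Gao and Zhu \cite{GZ} and of Gaia and Li \cite{GL} also yield branched surfaces, while the almost embedded surfaces of Zhou and Zhu \cite{ZZ} have uncontrolled genus. Rosenberg and Smith \cite{RS} conjectured that a three-sphere of positive sectional curvature contains an embedded sphere for each $H$. This fails for certain Berger spheres \cite{To}. Theorem \ref{main} proves the conjecture for immersions, under a much weaker hypothesis.

A branch point is {\bf false} if some neighborhood of it is mapped onto an embedded surface, and {\bf true} otherwise. For {\em minimizers}, true branch points were excluded by Osserman \cite{O}, Gulliver \cite{G73} and Alt \cite{Alt}. Gulliver treated projective planes in \cite{G13}, and Gao \cite{Gao} recently treated boundary points. All of these results rest on lowering the area, which by itself contradicts nothing at a saddle point. Even a stable branched surface might be a mountain pass, in the manner of a monkey saddle.

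We show that two true branch points always provide a way around the pass, using an idea of Pitts \cite{Pi} (section \ref{pass}). On a closed surface the total order of branching is even, so what remains is a single branch point of order at least two. This disappears under a generic perturbation of $h$, by a dimension count like that of B\"ohme and Tromba \cite{BT} (section \ref{generic}). It might return in the limit, through the collapse of a small Enneper surface. In section \ref{two} we show that this too provides a way around the pass, because a certain polynomial in two variables has connected level sets. The variations used there are finite versions of those in Tromba's book \cite{T}.

\section{Analysis of branch points}

We first recall some results from \cite{G73}, \cite{GOR} and \cite{G75}; see also sections 2 and 3 of \cite{G13}. Let $z_0$ be a branch point of order $m-1$ of an $h$-surface $f$. Choose normal coordinates $(p,t)\in\C\times\R$ at $f(z_0)$ such that $t=0$ is the limiting tangent plane. There is a $C^1$ parameter $w$ in which
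$$p=w^m,\qquad t=\phi(w).$$
The difference $\Phi(w)=\phi(w)-\phi(e^{2\pi i/m}w)$ of adjacent sheets solves a linear elliptic equation. It vanishes identically at a false branch point. At a true branch point,
\begin{equation}\label{asymp}
\Phi(w)=\re(a_0w^N)+o(|w|^N),\qquad a_0\neq0,\quad N>m,
\end{equation}
and this expansion may be differentiated. Summing over the sheets shows that $m$ does not divide $N$.

\begin{thm}\label{oss} {\rm(\cite{O}, \cite{G73}.)}
If $z_0$ is a true branch point, then $f$ may be replaced on an arbitrarily small disk about $z_0$ by a Lipschitz mapping $f^*$, with values arbitrarily near $f(z_0)$, so that $A-V_h$ decreases.
\end{thm}
\pf By \eqref{asymp}, $\Phi$ vanishes along an arc issuing from $0$, on which $\nabla\Phi\ne0$ away from $0$. Slit the disk along this arc and along its rotation by $2\pi/m$, and glue each bank of one slit to the opposite bank of the other. The new disk consists of the same oriented pieces, so $A$ and $V_h$ are unchanged. It has creases, and rounding them lowers $A-V_h$ to first order. \qed

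An $h$-surface is {\bf unramified} if no two disjoint open sets have the same image. Since $h>0$, sheets with the same image have the same orientation.

\begin{thm}\label{fund}
Every $h$-sphere has the form $\widetilde f\circ\pi$, where $\pi$ is a rational function and $\widetilde f$ is an unramified $h$-sphere. Moreover, a connected $h$-surface $f'$ which has a piece in common with $\widetilde f$ has the form $\widetilde f\circ\pi'$, with $\pi'$ meromorphic.
\end{thm}
\pf The first statement is the fundamental theorem of branched immersions (Theorem 4.5 of \cite{G75}), combined with the Riemann--Hurwitz formula. For the second, delete the discrete set of points where $f'$ is branched or takes a branch value of $\widetilde f$. Among the remaining points, those at which the germ of $f'$ is a germ of $\widetilde f$ form an open set, which is closed by unique continuation. This defines $\pi'$, and it is holomorphic. At a deleted point its cluster set is finite, so the singularity is removable. \qed

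All branch points of $\widetilde f$ are true, and their preimages are the true branch points of $\widetilde f\circ\pi$.

In a global orthonormal frame for $M$, $f_z$ is a null vector in $\C^3$. The nonzero null vectors form a space with fundamental group $\mathbb Z_2$, generated by any loop $e^{i\theta}C$. At a regular point $z=\infty$ we have $f_z\sim Cz^{-2}$. This proves

\begin{lem}\label{parity}
The total order of branching of an $h$-sphere is even. If nowhere vanishing null vectors converge uniformly on a disk to $z^k(C+o(1))$, $C\neq0$, then $k$ is even.
\end{lem}

\begin{lem}\label{stable}
Suppose stable $h$-surfaces $v_j$ without true branch points converge in $C^1$ on a disk to an $h$-surface $f$. Then $f$ has no true branch points.
\end{lem}
\pf Given $z_0$, choose a small disk $D$ about it, and a ball about $f(z_0)$ which misses $v_j(\partial D)$ for large $j$. On the part of $D$ which $v_j$ maps into the ball, identify points that define the same germ of surface. By unique continuation the quotient is a properly immersed surface, and the quotient mapping is a finite branched covering. Test functions pull back, so the quotient is stable.

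Its curvature is therefore bounded in a smaller ball, as in \cite{Sc}: otherwise, rescaling would give a complete, nonflat, two-sided stable minimal surface in $\R^3$, contrary to \cite{FS}. Thus $v_j$ maps a fixed neighborhood of $z_0$ into a graph with uniform derivative bounds. The same is then true of $f$. \qed

\section{Almost critical mappings}

Embed $M$ isometrically in Euclidean space, and choose $d_0>0$ so that the nearest-point projection $\Pi$ is smooth within distance $4d_0$ of $M$. A {\bf state} $\bu=(u,\mu)$ consists of a null-homotopic $u\in C^0\cap W^{1,2}(S^2,M)$, with a chosen value of $V_h(u)$, and a conformal structure, given by a measurable Beltrami coefficient with $\|\mu\|_\infty<1$. The volume is continued continuously along paths. Put
$$F(\bu)=E(u,\mu)-V_h(u).$$
Changes supported in disjoint sets have additive effects on $F$.

We have $\inf_\mu E(u,\mu)=A(u)$, and $E$ is convex in $\mu$ along pointwise hyperbolic geodesics. Hence {\em a path of mappings on which $A-V_h<c$ lifts to a path of states on which $F<c$}, with any end states satisfying $F<c$. Indeed, one $\mu$ serves on each short interval, and convexity lets us pass from one $\mu$ to the next.

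By the measurable Riemann mapping theorem, any given state may be reparameterized so that $\mu=0$. We then define its {\bf distance} to $(u+\xi,\mu')$ to be $\|\xi\|_\infty+\|\nabla\xi\|_2+\|\mu'\|_\infty$. Its {\bf slope} is the supremum of $\frac d{ds}F(\Pi(u+s\xi),s\mu')|_{s=0}$ over pairs $(\xi,\mu')$ of norm one. The slope {\em in an open set} uses only pairs compactly supported there. Where the energy is bounded, so are the second derivatives of $F$. Thus the slope changes by $O(r)$ over a distance $r$, and a state of slope at least $\eta$, $\eta\le1$, can be lowered monotonically by $\eta^2/C$. Varying $\mu$ alone shows that $E-A$ is at most a constant times the slope.

We shall often {\bf transplant} a deformation. Let $(g_\sigma,\mu_\sigma)$ be a compact family which agrees with $(f,0)$ outside a compact set $Z$, with $|g_\sigma-f|\le2d_0$. Put
$$T_\sigma(u,\mu)=\big(\Pi(u+g_\sigma-f),\ \mu+\mu_\sigma\big).$$
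If $\bu_j\to(f,0)$ in $W^{1,2}(Z)\times L^\infty(Z)$, then by dominated convergence
\begin{equation}\label{trans}
F(T_\sigma\bu_j)-F(\bu_j)\ \longrightarrow\ F(g_\sigma,\mu_\sigma)-F(f,0)
\end{equation}
uniformly in $\sigma$. Where the family is $C^2$ in $\sigma$, two derivatives converge as well.

\begin{thm}\label{compact}
There is $\theta>0$ with the following property. Let $u_j:\Omega\to M$, $\Omega\subset\C$, have bounded energy and slope in $\Omega$ tending to zero, with $\mu=0$. Then a subsequence converges strongly in $W^{1,2}_{loc}$, away from the points at which energy at least $\theta$ concentrates. The limit is constant or an $h$-surface.
\end{thm}
\pf We use an elementary inequality. If $v$ is the Newtonian potential on $\C$ of a vector measure $\tau$, then
\begin{equation}\label{iso}
A(v)\le C\|\tau\|^2 .
\end{equation}
Indeed, $|v_x\wedge v_y|$ is bounded by a constant times the integral of
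$$\frac{|(z-a)\wedge(z-b)|}{|z-a|^2|z-b|^2}$$
against $d|\tau|(a)\,d|\tau|(b)$. The integral of this kernel in $z$ is finite, and is independent of $a\ne b$ by scaling.

By the Hahn--Banach theorem, the Euclidean Laplacian of $u_j$ is $\tau_j+{\rm div}\,G_j$, where $G_j\to0$ in $L^2$, and $|\tau_j|\le C|\nabla u_j|^2$ up to a measure of mass $o(1)$. Pass to a subsequence with $u_j\rightharpoonup f$ and $|\nabla u_j|^2\rightharpoonup\mathfrak m$. Then $|\Delta f|\le C\mathfrak m$, and we may assume $\nabla u_j\to\nabla f$ in $L^1_{loc}$ and almost everywhere. Let $\chi\geq0$ be a cutoff function, and put $v_j=\chi(u_j-f)$. Since $E(u_j)-A(u_j)\to0$, the Brezis--Lieb lemma shows that $f$ is conformal and that $E(v_j)-A(v_j)\to0$.

Now $\Delta v_j$ is ${\rm div}(\chi G_j)$ plus a measure of mass at most $C\int\chi\,d\mathfrak m+o(1)$. The first term changes $v_j$ by $o(1)$ in energy. So \eqref{iso} gives, for the defect measure $\mathfrak m'=\mathfrak m-|\nabla f|^2$,
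$$\int\chi^2\,d\mathfrak m'\le C\Big(\int\chi\,d\mathfrak m\Big)^2 .$$
Using fine coverings, as in \cite{Li}, we see that $\mathfrak m'$ is carried by the atoms of $\mathfrak m$, and that each atom has mass at least $1/C$. Away from the atoms the convergence is strong, and $f$ is a weak solution of \eqref{eq}. Points have zero capacity, and weak solutions are smooth \cite{Ri}. \qed

For the same reason, an $h$-surface of finite energy on $\C$ extends to an $h$-sphere. For exact solutions, the usual small-energy estimates make the convergence smooth. We also note that {\em necks carry no area}: if $h_j$-surfaces with bounded $h_j$ have energy tending uniformly to zero on the dyadic parts of a long annulus, then their total energy there tends to zero. Otherwise, take a subannulus whose energy tends to a small $e>0$, and interpolate to constants at both ends. Then \eqref{iso} gives $e\le Ce^2$, a contradiction.

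\section{The mountain pass}\label{pass}

A {\bf bypass} of an $h$-sphere $f$ is a loop $(g_\sigma,\mu_\sigma)$ which passes through $(f,0)$ at $\sigma=0$, such that
\begin{itemize}
\item $|g_\sigma-f|<d_0$, and $F(g_\sigma,\mu_\sigma)<F(f,0)$ for all $\sigma\ne0$;
\item near $\sigma=0$ the loop is $C^2$, and $d^2F/d\sigma^2<0$.
\end{itemize}
Only differences of $F$ occur here, so $f$ need not be null-homotopic.

A bypass of $\widetilde f$ pulls back to a bypass of $\widetilde f\circ\pi$. An immersed $h$-sphere of index at least two has a bypass: take a small half-circle and its diameter in a negative plane of normal variations, with the induced conformal structures. Finally, a bypass may be made constant near $z=\infty$, at the cost of doubling $d_0$. Replace it by $(\Pi(f+\chi(g_\sigma-f)),\chi\mu_\sigma)$, where $\chi$ is a logarithmic cutoff. This changes $F$, and its first two derivatives near $\sigma=0$, arbitrarily little.

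Fix a smooth positive function $k$ and put $F_\lambda=\lambda E-V_k$. Let $\bu_{\rm in}$ be a constant state of volume zero. Suppose $F_\lambda(\bu_{\rm out})<0$ for all $\lambda$ in an open interval of positive numbers. Let $c_k(\lambda)$ be the infimum of $\max F_\lambda$ over paths from $\bu_{\rm in}$ to $\bu_{\rm out}$. This is a nondecreasing function of $\lambda$.

\begin{thm}\label{minmax}
Suppose $c_k$ is differentiable at $\lambda$, and put $h=k/\lambda$. Then there is an $h$-sphere of area at most $\Lambda=4(c_k'(\lambda)+2)$ which has no bypass and at most one true branch point.
\end{thm}

We begin by choosing good paths, using Struwe's monotonicity argument \cite{St}. For small $\delta>0$, take a path on which $F_{\lambda+\delta}\le c_k(\lambda)+\eps$, where $\eps=(c_k'(\lambda)+2)\delta$. Wherever $F_\lambda\ge c_k(\lambda)-3\eps$ on this path, we have $\delta E\le4\eps$. Divide by $\lambda$, and write $c=c_k(\lambda)/\lambda$. We obtain paths $\gamma_j$ and numbers $\eps_j\to0$ such that $F\le c+\eps_j$ on $\gamma_j$, and $E\le\Lambda$ wherever $F\ge c-3\eps_j$. Call a state of $\gamma_j$ {\bf high} if $F\ge c-2\eps_j$.

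Put $\eta_j=\eps_j^{1/4}$. By a partition of unity along the path, choose directions of bounded norm in which the high states of slope at least $\eta_j$ descend at rate $\eta_j/2$. Cut these off within $\{F>c-3\eps_j\}$, and take a step of length $\eta_j/C$. Then $F$ increases nowhere, and on those states it drops by much more than $\eps_j$. We may therefore assume that all high states have slope $o(1)$ and energy at most $\Lambda+o(1)$.

By the isoperimetric inequality there is $\theta_1>0$ such that, along any path with $E\le\theta_1$, we have $|V_h-v|\le E/2$ for a fixed multiple $v$ of $\int_Mh$. Hence $c\ge\theta_1/2$. Also, high states have $E\ge\theta_1/4$ for large $j$. Otherwise, follow the path backward until $E=\theta_1$: there $F$ has risen by $\theta_1/8$, which is impossible. If $E=\theta_1$ is never reached, then $v=0$ and the state was not high.

A {\bf critical sequence} is a sequence of states $\bu_j$ with
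$$F(\bu_j)<c+2\eps_j,\qquad \theta_1/5\le E(\bu_j)\le\Lambda+o(1),\qquad {\rm slope}\to0 .$$
A {\bf limit} of it is an $h$-sphere $f$ such that $u_j\to f$ strongly in $W^{1,2}_{loc}(\C)$, along a subsequence, in parameterizations with $\mu_j=0$. Limits exist, and we may prescribe which point of the domain of $\bu_j$ is placed at $\infty$. Indeed, translate and dilate so that the largest energy in a unit disk is a fixed number less than $\min(\theta,\theta_1/5)$, attained at the origin, and apply Theorem \ref{compact}.

A {\bf descent} of $\bu_j$ is a path starting at $\bu_j$ on which $F<F(\bu_j)+\eps_j$, and which ends with $F<F(\bu_j)-4\eps_j$. The following lemma replaces Theorem \ref{oss}. The difficulty is that only the small rise $\eps_j$ is allowed.

\begin{lem}\label{descent}
Let $u_j\to f$ as above, and let $z_0\in\C$ be a true branch point of $f$. For any disk $D'$ about $z_0$ and all large $j$, the state $\bu_j$ has a descent supported in $D'$.
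\end{lem}
\pf Suppose this fails along a subsequence. Take $z_0=0$, and write $f=\widetilde f\circ\pi$ with $\pi(0)=0$. Shrink $D'$ so that $\pi$ has no poles there, $f\neq f(0)$ on $\overline{D'}\setminus\{0\}$, and the energy of $f$ in $D'$ is much less than $\theta$ and $\theta_1$. Choose concentric disks $D\Subset D''\Subset D'$ so that, along a subsequence, $u_j\to f$ uniformly on $\partial D$.

Consider the states which can be reached from $\bu_j$ by paths supported in $\overline D$ on which $F<F(\bu_j)+\eps_j$. Apply the isoperimetric inequality to the sphere formed by the old and new disks. It shows that all these states have energy less than $\theta/2$ in $D'$. Let $\bv_{ji}$, $i=1,2,\dots$, be a minimizing sequence for $F$ among them, with $F(\bv_{ji})\le F(\bu_j)$. Since there is no descent, their slopes in $D'$ are $O(\sqrt{\eps_j})$.

Uniformize $\bv_{ji}$ by the homeomorphism $\Psi_{ji}(z)=z+O(1/z)$, which is conformal outside $\overline D$, and call the resulting mapping $v_{ji}$. Pass to subsequences, first in $i$ and then in $j$. Then $v_{ji}\rightharpoonup v_j\rightharpoonup f'$, and outside $\overline D$ the $\Psi_{ji}$ converge to a univalent function $\Psi$. From now on $j$ is large, and $i$ is large depending on $j$. By Theorem \ref{compact}, the convergence to $f'$ is strong on the domain $\Omega$ bounded by $\Psi(\partial D'')$. There $f'$ is an $h$-surface, and $f'\circ\Psi=f$ on $D''\setminus\overline D$. By Theorem \ref{fund}, $f'=\widetilde f\circ\pi'$, with $\pi'\circ\Psi=\pi$ on this annulus. The argument principle gives a zero $z'\in\Omega$ of $\pi'$. Thus $z'$ is a true branch point of $f'$, and $f'(z')=f(0)$.

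We claim that a small disk $\Delta$ about $z'$ lies in $\Psi_{ji}(D)$. The curves $\Psi_{ji}(\partial D)$ have diameter bounded below, and on them $v_{ji}$ stays a definite distance from $f(0)$. If they met $\Delta$, they would meet every slightly larger concentric circle. This contradicts the uniform convergence of a subsequence on almost every circle. If instead $\Delta$ lay outside these curves, the conformal mappings $\Psi_{ji}^{-1}:\Delta\to D'\setminus D$ would subconverge to a univalent or a constant mapping. Then $f'$ would omit $f(0)$ on $\Delta$, or have no energy there. This proves the claim.

Now fix $j$. Since $\bv_{ji}$ is minimizing, its slope in $\Delta$ tends to zero as $i\to\infty$. So $v_{ji}\to v_j$ strongly in $\Delta$, and $v_j$ is an $h$-surface there. By \eqref{trans}, no small deformation compactly supported in $\Delta$ can lower $F(v_j,0)$ while rising by less than $\eps_j/2$ on the way. In particular, $v_j$ is stable.

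Nor has $v_j$ a true branch point in $\Delta$. At such a point, take $f^*$ from Theorem \ref{oss} on a tiny disk, and use coordinates centered at the image point. Let $\chi$ be a cutoff equal to $1$ on this disk and supported in its double. Deform $v_j$ linearly to $(1-\chi)v_j$. Change $\mu$ on the disk, where the mapping is now constant, so that the energy of $f^*$ nearly equals its area. Then deform linearly to $f^*$. The rise of $F$ tends to zero with the size of the disk, and the final value is lower.

Finally $v_j\to f'$ smoothly in $\Delta$, which contradicts Lemma \ref{stable} at $z'$. \qed

\noindent{\it Proof of Theorem \ref{minmax}:}
Suppose that every $h$-sphere of area at most $\Lambda$ has a bypass or at least two true branch points.

Give a state with $F<c$ one of two {\bf colors}, according as it can or cannot be joined to $\bu_{\rm in}$ within $\{F<c\}$. Then $\bu_{\rm in}$ and $\bu_{\rm out}$ have different colors. A descent has the color of its end. {\em Two descents of $\bu_j$ with disjoint supports have the same color}, since after performing either one we can perform the other within $\{F<c\}$.

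A descent has {\em size $r$} in either of two cases. It is {\em local} if it is supported in a compact subset of a disk which is round for $\mu_j$ and has energy less than $r$. It is {\em short} if it stays at distance less than $r$ from $\bu_j$.

{\em Step 1: existence.} Let $f$ be a limit of a critical sequence. Suppose $f$ has a bypass, which we make constant near $\infty$. By \eqref{trans}, $F(T_\sigma\bu_j)$ is concave on a small interval $|\sigma|\le\sigma_0$, and is lower by a fixed amount at both ends. It is therefore nonincreasing in one of the two directions. This gives a short descent, whose size is small with $\sigma_0$. If $f$ has no bypass, it has a true branch point in $\C$, and Lemma \ref{descent} gives local descents of any prescribed size. In both cases the support lies in a fixed compact subset of $\C$.

It follows that, for some $r_j\to0$, every high state of $\gamma_j$ has a descent of size $r_j$. Such a descent carries over to nearby states, with the same color, by adding the difference of the states and projecting. Now $\gamma_j$ contains an interval of high states whose ends have $F=c-2\eps_j$ and have different colors. At an end, every descent has the color of that end. By connectedness, some high state $\bu_j$ has two descents of size $r_j$ with different colors. We show that this is impossible.

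{\em Step 2: for any critical sequence, two local descents of size $o(1)$ eventually have the same color.} This is clear if their disks are disjoint. Otherwise, place a common point at $\infty$ and take a limit $f$. Since $f$ is not constant on any open set, both disks leave every compact subset of $\C$. The descent of Step 1 is disjoint from both, so all three colors agree.

{\em Step 3: the general case.} By Step 2, at most one of the two descents is local. If one is, place a point of its disk at $\infty$. Take a limit $f$. On compact subsets of $\C$, all states along both descents converge to $(f,0)$.

Suppose $f$ has a bypass. By concavity, each of the two ends $\bv$ is joined within $\{F<c\}$ to $T_{\sigma_0}\bv$ or to $T_{-\sigma_0}\bv$. These two states are joined to each other by the rest of the transplanted bypass. Moreover, $T_{\sigma_0}$ carries both descents entirely into $\{F<c\}$. So the two ends have the same color.

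Suppose instead that $f$ has a true branch point in $\C$. Any choice of states along the short descents is a critical sequence, again with limit $f$. By Lemma \ref{descent} these states have local descents of size $o(1)$, and by Step 2 their color is well defined. This color is locally constant along a short descent, and at its end it is the color of the end. So each short descent has the color of the local descents of $\bu_j$, and again the two colors agree. \qed

\section{A single branch point}\label{generic}

\begin{thm}\label{gen}
For a dense set of positive functions $k\in C^\infty(M)$, and for all $\lambda>0$, no unramified $k/\lambda$-sphere has exactly one branch point.
\end{thm}
\pf Let $f_0$ be an unramified $k_0/\lambda_0$-sphere whose only branch point is $z=0$, of order $m-1$. By Lemma \ref{parity}, $m\geq3$. Consider the triples $(k,\lambda,f)$ in a small closed $C^{m+2}$ neighborhood of $(k_0,\lambda_0,f_0)$, such that $f$ is a $k/\lambda$-sphere with $df=O(|z|^{m-1})$. By elliptic regularity, the functions $k$ which occur form a closed set. We show that it has no interior. The theorem then follows from separability and Baire's theorem.

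Write the induced metric of $f_0$ as $J$ times the round metric. Dividing \eqref{eq} by $z^{m-1}$ shows that $z^{1-m}\partial_zf_0$, and hence $\nu$, is $C^{1,\alpha}$ near $0$ for all $\alpha<1$. So the Jacobi operator $\mathcal L=-\Delta_{S^2}-J\beta$ has a H\"older continuous potential. Let $c^{0,\alpha}$ and $c^{2,\alpha}$ be the closures of $C^\infty$ in the H\"older spaces. The operator
$$\mathcal L:\{\varphi\in c^{2,\alpha}:\mbox{the 2-jet of $\varphi$ at $0$ vanishes}\}\to\{\psi\in c^{0,\alpha}:\psi(0)=0\}$$
has Fredholm index $-6+1=-5$. Let $d$ be the dimension of its kernel, and choose points $z_1,\dots,z_d$ at which no nonzero element of the kernel vanishes simultaneously.

The functions $J\,\dot k\circ f_0$, for $\dot k\in C^\infty(M)$, span the cokernel. To see this, consider a functional which annihilates them and the range. Away from $0$ it is a solution of $\mathcal L\omega=0$. Since $f_0$ is unramified, it embeds the preimage of some open set that meets its image, and $\omega$ vanishes on this preimage. By unique continuation, $\omega=0$ away from $0$. Smooth functions supported away from $0$ are dense in the target space, so the functional is zero. We may therefore choose a space $\mathcal S$ of functions $\dot k$, of dimension $d+5$, which maps isomorphically onto the cokernel.

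Compose each $f$ with a M\"obius transformation fixing $0$, so that $f-f_0$ is $L^2$-orthogonal to $df_0(X)$ for all holomorphic vector fields $X$ vanishing at $0$. Let $\Xi(\lambda,f)\in\R^{d+4}$ consist of $\lambda$, the three coordinates of $f(0)$, and the numbers $\langle f(z_i),\nu(z_i)\rangle$. We claim that, in a small enough neighborhood,
\begin{equation}\label{lip}
|k-k'|\le C\,|\Xi(\lambda,f)-\Xi(\lambda',f')|\qquad\mbox{whenever }k-k'\in\mathcal S .
\end{equation}
If not, divide the differences along a sequence of counterexamples by $|k-k'|+\|f-f'\|_{C^{m+1}}$. By Schauder estimates, they subconverge to a nonzero solution $(\dot k,\xi)$ of the linearized equations, with $\dot\lambda=0$ and $\xi=O(|z|^m)$. The normal part $\varphi$ of $\xi$ is $O(|z|^3)$, vanishes at each $z_i$, and satisfies $\lambda_0\mathcal L\varphi=J\,\dot k\circ f_0$. Hence $\dot k=0$, and then $\varphi=0$. So $\xi=df_0(X)$, where $X$ is holomorphic by the linearized conformality relation, and $X=O(|z|)$. The orthogonality condition gives $\xi=0$, a contradiction.

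By \eqref{lip}, the functions $k$ which occur meet each translate of $\mathcal S$ in a Lipschitz image of a subset of $\R^{d+4}$. This has measure zero. \qed

\section{Branch points of order two}\label{two}

\begin{thm}\label{enneper}
Let $h_j\to h$ smoothly. Suppose that immersed $h_j$-spheres $f_j$ converge smoothly to an $h$-sphere $f$ which has a true branch point of order two. Then infinitely many of the $f_j$ have a bypass.
\end{thm}

We first study a linear problem. Let $L(z)=z^3+az+b$. Call $(L,r)$ {\em admissible} if the critical values of $L$ have modulus less than $r^3$. Then $\Delta(L,r)=\{|L|<r^3\}$ is a disk, and $w=L(z)^{1/3}\sim z$ maps its exterior conformally onto $\{|w|>r\}$. Sewing in $\Delta(L,r)$ in place of $\{|w|<r\}$ moves and splits the branch point of $p=w^3$.

For a polynomial $q$, let $G_q(L,r)$ be the energy of the harmonic function on $\Delta(L,r)$ with boundary values $\re q(w)$, minus the energy of $\re q$ on $\{|w|<r\}$. By Dirichlet's principle, $G_q$ is nonincreasing in $r$. Write $q(w(z))=q_+(z)+q_-(z)$, where $q_+$ is a polynomial and $q_-=O(1/z)$. Let $[\,\cdot\,]$ denote the coefficient of $1/z$ at infinity, and put
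$$P_q(L)=[\,q_-\,q_+'\,].$$
Green's formula gives
\begin{equation}\label{G}
G_q(L,r)=\pi\re P_q(L)+e,\qquad 0\le e=O(r^{-2}).
\end{equation}
Here $e$ is the energy of $\re q_-$ outside $\Delta(L,r)$, plus the energy of its harmonic extension inside.

Write $P_n$ for $P_q$ when $q=w^n$. It is a polynomial in $a$ and $b$, homogeneous of weight $2n$ when $a$ and $b$ have weights $2$ and $3$. For example, $P_2=-\frac29a^2$.

\begin{lem}\label{poly}
Suppose $3$ does not divide $n$. Then the coefficient $\kappa_n$ of $a^n$ in $P_n$ is nonzero. If $n>3$, the set $\{\re(\kappa P_n)<0\}\subset\C^2$ is connected for every $\kappa\neq0$.
\end{lem}
\pf Put $\alpha=n/3$ and $q=L^\alpha$. A variation $\dot L$ gives $\dot q=q'\dot L/L'$. Integrating by parts, we find
\begin{equation}\label{dP}
\dot P_n=\big[\dot q\,(q_+'-q_-')\big]=\Big[\frac{(q_+')^2\dot L}{L'}\Big]=\sum_{L'(\zeta)=0}\frac{q_+'(\zeta)^2\,\dot L(\zeta)}{L''(\zeta)}\qquad(a\ne0).
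\end{equation}
At a critical point of $P_n$ with $a\neq0$, we would therefore have $q_+'=SL'$ for a polynomial $S$. Then $S=\alpha L^{\alpha-1}+O(z^{-4})$. The polynomial $S'L-(\alpha-1)SL'$ is thus $O(z^{-2})$, so it vanishes, and $S=\alpha L^{\alpha-1}$. This forces $L$ to be a cube, so that $a=0$. Hence {\em $P_n$ has no critical point with $a\ne0$}.

By its weight, $P_n$ is even in $b$. If $\kappa_n=0$, then $(1,0)$ would be a critical point, by Euler's relation. So $\kappa_n\neq0$.

Now let $n=3l+s$, with $l\ge1$ and $s\in\{1,2\}$. As a polynomial in $b$, $q_+'$ has leading term $\binom\alpha l b^l\,sz^{s-1}$. By \eqref{dP}, $\partial_aP_n=\frac16\sum q_+'(\zeta)^2$, which has degree $2l$ in $b$. So $P_n(1,\cdot)$ is nonconstant, and $P_n$ has a zero at which its gradient does not vanish. By homogeneity, $P_n:\{P_n\ne0\}\to\C\setminus\{0\}$ is a fiber bundle with connected total space. A small loop about this zero maps to a generator of the fundamental group of the base. Hence the fibers are connected, and so is the preimage of an open half-plane. \qed

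\noindent{\it Proof of Theorem \ref{enneper}:}
We pass to subsequences freely. All changes will take place in a small disk with small image. The condition involving $d_0$ is therefore automatic.

{\em Step 1: Enneper's surface.} Let $Y_j$ be the null vector $\partial_zf_j$ in an orthonormal frame. Its limit is $Cz^2+O(|z|^3)$. Move the origin to a point near the branch point where $|Y_j|$ is least, and put $\ell_j=|Y_j(0)|^{1/2}+|\nabla Y_j(0)|$. Then $0<\ell_j\to0$. By Taylor's formula,
\begin{equation}\label{taylor}
Y_j(z)=Cz^2+O(\ell_j^2+\ell_j|z|)+o(|z|^2)\qquad(j\to\infty,\ z\to0).
\end{equation}
Since $\partial_{\bar z}Y_j=O(|Y_j|^2)$, the functions $\ell_j^{-2}Y_j(\ell_jz)$ converge to a null polynomial $C_0+C_1z+Cz^2$. Here $(C_0,C_1)\ne0$, and the modulus is least at $0$. If this polynomial had a zero, it would have a simple zero at $0$, contrary to Lemma \ref{parity}. A quadratic null polynomial without zeros is the derivative of Enneper's surface.

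Thus we may adjust $\ell_j$, the parameter $z$, and the normal coordinates $(p,t)$ so that $\ell_j^{-3}f_j(\ell_jz)$ converges smoothly on compact sets to
$$\mathcal E(z)=(z^3-3\bar z,\ 3\re z^2).$$
By \eqref{taylor}, there are a large $R$ and a small $\rho$ such that, for $R\ell_j/2\le|w|\le\rho$, the surface $f_j$ is a graph $p=w^3$, $t=\phi_j(w)$. Its gradient with respect to $p$ tends to zero as $j\to\infty$, $w\to0$ and $|w|/\ell_j\to\infty$.

Let $\bar\phi_j(p)$ be the average of the three sheets, and put $\psi_j=\phi_j-\bar\phi_j$. Extend $\bar\phi_j$ over the center by multiplying it by a cutoff which vanishes for $|w|\le R\ell_j/2$ and equals $1$ for $|w|\geq R\ell_j$. Put
$$\omega_j(r)=\max\{|\psi_j(w)|:\ r/2\le|w|\le r\}.$$

{\em Step 2: growth.} At scales which are large multiples of $\ell_j$, $\psi_j$ is asymptotic to $3\ell_j\re w^2$. By \eqref{asymp}, we may choose $\rho_j\to0$ so slowly that $\rho_j/\ell_j\to\infty$ and $\psi_j(\rho_jw)/\omega_j(\rho_j)$ converges to $\re(a_1w^N)$ on $\C\setminus\{0\}$. Here $a_1\neq0$, $N>3$, and $3$ does not divide $N$. We claim that
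\begin{equation}\label{growth}
C^{-1}(r/r')^{3/2}\le\omega_j(r)/\omega_j(r')\le C(r/r')^{N+1/2}\qquad(R\ell_j\le r'\le r\le\rho_j).
\end{equation}

This is the usual three-annulus argument. The function $\psi_j$ is a linear combination of differences of sheets. These solve linear equations which, after rescaling at any scale between $\ell_j$ and $1$ and far from both, converge to Laplace's equation. If the left inequality fails, rescale at the maximum of $s^{-3/2}\omega_j(s)$ on $[R\ell_j,r]$. If the right inequality fails, rescale at the maximum of $s^{-N-1/2}\omega_j(s)$ on $[r',\rho_j]$. The known behavior at the two ends shows that the chosen scale is much larger than $\ell_j$, and in the second case much smaller than $\rho_j$. The limit is a nonzero harmonic function. It either vanishes on an annulus, or is bounded on $\C\setminus\{0\}$ by a multiple of $|w|^{3/2}$ or of $|w|^{N+1/2}$. All of these are impossible.

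Call $r_j\le\rho_j$ an {\em intermediate} sequence if $r_j/\ell_j\to\infty$. For such a sequence, \eqref{growth} gives
$$\psi_j(r_jw)/\omega_j(r_j)\to\re q(w).$$
Here $q\neq0$ is a polynomial whose exponents lie between $2$ and $N$. None of them is divisible by $3$, since the sum of $\psi_j$ over the sheets is zero.

{\em Step 3: comparison surfaces.} For admissible $(L,r)$ with $R\ell_j\le r\le\rho$, let $\psi$ be harmonic on $\Delta(L,r)$ with boundary values $\psi_j(w)$. Let $S_j(L,r)$ be the surface obtained by replacing the part of $f_j$ inside $|w|=r$ by
$$z\mapsto\big(L(z),\ \bar\phi_j(L(z))+\psi(z)\big).$$
The admissible pairs form a contractible set, so these surfaces may be parameterized continuously on $S^2$. Let $D_j(L,r)$ be the value of $A-V_{h_j}$ on $S_j(L,r)$, minus its value on $f_j$. Write $r_jL$ for $z^3+r_j^2az+r_j^3b$. For an intermediate sequence, we claim that
\begin{equation}\label{conv}
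\omega_j(r_j)^{-2}\,D_j(r_jL,\,r_jr)\to G_q(L,r),
\end{equation}
locally uniformly in $(L,r)$.

On graphs, $A-V_{h_j}$ has an integrand $I(p,t,\nabla t)$. Its derivatives $I_{\xi\xi}$ and $I_{t\xi}$ are bounded, $|I_{tt}|\le C(1+|\xi|)$, and $I_{\xi\xi}(0,0,0)$ is the identity. Expand $I$ about $\bar\phi_j$ on each sheet. The sum of $\psi$ over the sheets is harmonic in $p$ with zero boundary values, so it vanishes. Thus the linear terms cancel, for $\psi$ as well as for $\psi_j$. The terms of order zero are the same for both surfaces.

Divide the quadratic remainders by $\omega_j(r_j)^2$. The terms involving undifferentiated functions are $O(r_j^3)$. The others converge to the two energies in $G_q$, by dominated convergence, since the gradients tend to zero almost everywhere. The left inequality in \eqref{growth} shows that the energy of $\psi_j$ near the center is negligible. The core $|w|\le R\ell_j$ contributes $O(\ell_j^6)=o(\omega_j(r_j)^2)$. This proves \eqref{conv}.

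{\em Step 4: leaving Enneper's surface.} Fix $K$, large depending only on $N$. Let $s$ be large, and put $r=K\sqrt s$. For real $a$ with $|a|\le s$, let $L_a=z^3+az$. Define $\mathcal E_a$ by sewing $\Delta(L_a,r)$ into the domain of $\mathcal E$, and extending the boundary values harmonically. With the conformal structure of the sewn surface, this is a smooth curve of states through $\mathcal E_0=\mathcal E$.

The components of $\mathcal E$ are the real parts of $w^3-3w$, of $-i(w^3+3w)$ and of $3w^2$. Since $[wL']=0$, the corresponding polynomials $P_q$ are $9P_1$, $-9P_1$ and $9P_2$. By \eqref{G}, the energy changes by
$$-2\pi a^2+O(a^2r^{-2}+a^4r^{-4})\le-\pi a^2 .$$

Next we join $\mathcal E_{\pm s}$ to the comparison surface $S(L_{\pm s},r)$ of Enneper's surface itself. On $\mathcal E$, the graph parameter differs from the conformal parameter by $O(1/|w|)$, and $\phi=3\re w^2+O(1)$. After a small reparameterization on $r\le|w|\le2r$, the two mappings therefore agree for $|w|\geq2r$. Inside, the energy of their difference is $O(s)$ in the component $p$, and $o(s^2)$ in the component $t$.

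The area of a disk is at most its signed projected area, which depends only on its boundary, plus $\int(2|p_{\bar z}|^2+\frac12|\nabla t|^2)$. Equality holds for $\mathcal E$. So along the linear interpolation, the area exceeds that of $\mathcal E$ by at most
$$s^2\big(G_{3w^2}(L_{\pm1},K)+o(1)\big)<0 .$$

For fixed $s$, add these deformations to $\ell_j^{-3}f_j(\ell_jz)$. The rescaled metrics converge to the Euclidean metric, and the volume term tends to zero. Now let $s=s_j\to\infty$ slowly. We obtain a curve of states through $f_j$, on which $F$ has a strict maximum at $f_j$, with negative second derivative. Its two ends are joined, below the level of $f_j$, to the surfaces $S_j(\ell_jL_{\pm s_j},K\sqrt{s_j}\,\ell_j)$. It remains to join these two surfaces to each other below that level.

{\em Step 5: crossing the scales.} Let $\delta=\frac12K^{-2N}\min|\kappa_n|$, the minimum being over $2\le n\le N$ not divisible by $3$. Fix one of the two ends. Call $r$ {\em good} if there is $L$, with $(L,r/2)$ admissible, such that $S_j(L,r)$ is joined to this end below the level of $f_j$, and
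$$D_j(L,r)\le-\delta\,\omega_j(r)^2 .$$
By Step 4 and \eqref{G}, there is a good intermediate sequence.

We claim that if $r_j$ is a good intermediate sequence, then for some $K'>2$ the scale $K'r_j$ is good along a subsequence. In the limit \eqref{conv} we have $L$ with $G_q(L,1)\le-\delta$, and hence $\re P_q(L)<0$. Let $q_nw^n$ be the leading term of $q$. Keep $b$ fixed. By Lemma \ref{poly}, $P_q$ is a polynomial in $a$ with leading term $q_n^2\kappa_na^n$. The ray $P_q(L)-[0,\infty)$ therefore lifts to a path along which $a\to\infty$. By \eqref{G} and scaling, along this path
$$\limsup\ \frac{G_q(L,K|a|^{1/2})}{\max\{|\re q(w)|^2:|w|\le K|a|^{1/2}\}}\le-|\kappa_n|K^{-2n}\le-2\delta .$$
Now increase $r$ from $1$ to a very large value, move $a$ far along the path, and then decrease $r$ to $K'=K|a|^{1/2}$. By \eqref{G} and monotonicity in $r$, we have $G_q<0$ throughout. The claim follows from \eqref{conv}.

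Choose good scales $r_j\le\rho_j$ which exceed half the supremum of the good scales up to $\rho_j$. By the claim, $r_j/\rho_j$ is bounded below along a subsequence. Do this for both ends, and apply \eqref{conv} at the scale $\rho_j$, where $q=a_1w^N$. We obtain pairs $(L^\pm,r^\pm)$ with $G_q<0$, so that $\re(a_1^2P_N(L^\pm))<0$. By Lemma \ref{poly}, $L^+$ and $L^-$ are joined by a path on which $\re(a_1^2P_N)<0$. Taking $r$ large on this path, we join the two pairs within $\{G_q<0\}$. By \eqref{conv}, the corresponding comparison surfaces lie below the level of $f_j$. Lifting to a path of states completes the bypass. \qed

\section{An immersion of $S^2$}

We can now prove Theorem \ref{main}. Let $H=1/\lambda_0>H_0(M)$. Choose $\bu_{\rm out}$ with $\lambda_0E-V_1<0$. It may be used for all $\lambda$ near $\lambda_0$ and all $k$ near $1$.

Let $k$ be as in Theorem \ref{gen}, and let $c_k$ be differentiable at $\lambda$. Theorem \ref{minmax} gives a $k/\lambda$-sphere $\widetilde f\circ\pi$ with at most one true branch point. Then $\widetilde f$ has at most one branch point, and hence none. Thus $\widetilde f$ is an immersion. It has no bypass, so its index is at most one.

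We next choose $h_j=k_j/\lambda_j\to H$ so that these immersions $f_j$ have bounded area. For part (a), suppose $c_1$ is differentiable at $\lambda_0$, as it is almost everywhere. Given a small $s>0$, choose $k$ close to $1$ as in Theorem \ref{gen}. After multiplying $k$ by a constant, we may write $k\,{\rm vol}={\rm vol}+d\vartheta$ with $|\vartheta|\le s^2$. Then
$$c_1(\lambda-s^2)\le c_k(\lambda)\le c_1(\lambda+s^2).$$
The increment of $c_k$ on $[\lambda_0,\lambda_0+s]$ is therefore at most $(c_1'(\lambda_0)+1)s$. So $c_k'\le c_1'(\lambda_0)+1$ at some point of this interval, and Theorem \ref{minmax} bounds the area. Let $s\to0$.

For part (b), we use Hersch's argument \cite{He}, in a form that will be needed again. Let $\varphi_1>0$ be the first eigenfunction of the Jacobi operator of $f_j$, and let $0\le\chi\le1$ be any nonzero Lipschitz function. There is a conformal diffeomorphism $\Psi$ onto the unit sphere with $\int\varphi_1\chi\Psi\,dA=0$. Since the index is at most one, the form \eqref{Q} is nonnegative on the components of $\chi\Psi$. Summing over them gives
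\begin{equation}\label{hersch}
\int\beta\chi^2\,dA\le8\pi+\int|\nabla\chi|^2\,dA .
\end{equation}
Take $\chi=1$. If $\mathcal K$ is the Gauss curvature, the Gauss equation gives
$$|B|^2+{\rm Ric}(\nu,\nu)\ge\tfrac12\scal+\tfrac34h_j^2-\mathcal K .$$
Hence $\int(\frac12\scal+\frac34h_j^2-|\nabla h_j|)\,dA\le12\pi$. This bounds the area for any choice of $h_j\to H$, and gives the stated constant in the limit.

In both cases we now let $j\to\infty$. Rescale repeatedly as in \cite{Pa}, using Theorem \ref{compact} and the fact that necks carry no area. A subsequence converges, with no loss of area, to a tree of $H$-spheres $f^1,\dots,f^n$, $n\ge1$. The convergence is smooth away from finitely many points on each sphere, and each $f^i$ has index at most one. Let $b_i$ be the total order of branching of $f^i$, so that its total curvature is $2\pi(2+b_i)$.

Remove small disks about these points and about the branch points, and let $U_j$ be the part of the domain of $f_j$ not accounted for by what remains. It has small area. By the Gauss--Bonnet theorem, $-\int_{U_j}\mathcal K$ is close to $2\pi\sum(2+b_i)-4\pi$. We may take the disks so small that there is a logarithmic cutoff $\chi$, equal to $1$ on $U_j$, whose energy is small and whose support has small area. Since $\beta\geq|B|^2-C\ge-2\mathcal K-C'$, inequality \eqref{hersch} gives in the limit
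$$\sum_{i=1}^n(2+b_i)\le4 .$$

If $n=2$, both spheres are immersed, and we are done. If $n=1$, no energy concentrates after a M\"obius reparameterization, so $f_j\to f^1$ smoothly. By Lemma \ref{parity}, $f^1$ is either immersed or has a single branch point, of order two. The $f_j$ have no bypass, so by Theorem \ref{enneper} such a branch point is not true. In either case $f^1$ has no true branch points, and Theorem \ref{fund} writes it as a covering of an immersed $H$-sphere. The area and the index of this sphere are at most those of $f^1$. \qed

\begin{rem}\rm
The threshold $H_0(M)$ cannot be lowered in general. If $M$ is hyperbolic, then $H_0(M)=2$, and there are no $H$-spheres with $H\le2$. We have not shown that the spheres of Theorem \ref{main} are Alexandrov embedded, nor that they attain the min-max value for the limiting function $h=H$.
\end{rem}

\begin{rem}\rm
The proof of part (a) does not use that the limiting mean curvature is constant. For any smooth positive function $k$, it gives an immersed sphere of prescribed mean curvature $Hk$ for almost every $H>\inf A/V_k$. On a three-sphere, this means almost every $H>0$.
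\end{rem}

\end{document}
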